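\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{The basis problem for Siegel modular forms of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

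\begin{abstract}
B\"ocherer and Freitag showed that Siegel modular forms of level one, degree $n$, and weight $k\equiv 0 \pmod 4$ are spanned by theta series of even unimodular lattices when $k>2n$ and when $k<n/2$, respectively. Using Arthur's classification, we decide every remaining case: apart from three explicit pairs $(k,n)$, theta series fail to span exactly when $k\ge 16$ and $2k/3<n\le 2k-12$. We also find the sharp thresholds for theta series with harmonic coefficients, which depend on the parity of the weight.
\end{abstract}

\maketitle


\section{Introduction}


Eichler's basis problem asks whether a given space of modular forms is spanned by theta series. For the full Siegel modular group, B\"ocherer answered it affirmatively when the weight is more than twice the degree, and Freitag did so when the degree is more than twice the weight.

Between these two ranges both answers are known to occur, and one wants to know which occurs where. There are two difficulties. The $L$-values that detect theta series no longer lie in the region of absolute convergence. Moreover, Siegel's operator need not be surjective, so the problem does not reduce to one about cusp forms.

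In this paper we solve the problem in every weight and degree, and determine how the answer changes when harmonic coefficients are allowed. The proofs combine the doubling method with Arthur's multiplicity formula; see Remark \ref{rem:inputs} for the status of the results on which they depend.


\subsection{Theta series of even unimodular lattices}


Write $M_k(\Gamma_n)$ for the space of Siegel modular forms of weight $k$ for $\Gamma_n=\Sp_{2n}(\Z)$, and $S_k(\Gamma_n)$ for its subspace of cusp forms.

Let $k$ be a positive multiple of $4$. A positive definite even unimodular lattice $L$ of rank $2k$ has a theta series
\[
\theta^{(n)}_L(Z)=\sum_{x\in L^n} e^{\pi i \Tr (Q(x)Z)} \in M_k(\Gamma_n),
\]
where $Q(x)$ is the Gram matrix of the $n$-tuple $x$. Let
\[
\Theta^n_k\subset M_k(\Gamma_n)
\]
be the span of these series as $L$ varies. The basis problem is to decide when this inclusion is an equality.

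Equality holds for $k>2n$ by \cite{Bo1}, and for $n>2k$ by \cite{Fre}. In the intermediate range, Weissauer \cite{Wei2} and B\"ocherer \cite{Bo2} related the question to zeros and poles of standard $L$-functions. For $k\le 12$ equality holds in every degree, by work of Chenevier--Lannes \cite{CL} completed by Chenevier--Ta\"ibi \cite[\S 5]{CT}.

In the other direction, Kohnen--Salvati Manni \cite{KS} showed that Ikeda lifts with $n>k$ do not lie in $\Theta_k^n$; see also \cite{SP}. An Ikeda lift also gives a counterexample for $(k,n)=(16,14)$, as observed in \cite[\S 7.3]{CL}. Our first result is the complete answer.

\begin{theorem}\label{thm:A}
Let $k$ be a positive multiple of $4$, and let $n\ge 1$. Then $\Theta_k^n\neq M_k(\Gamma_n)$ if and only if
\[
k\ge 16,\qquad \frac{2k}{3}<n\le 2k-12,
\]
and $(k,n)$ is none of $(16,11)$, $(28,19)$, $(40,27)$. In all these cases there is a cuspidal eigenform outside $\Theta_k^n$.
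\end{theorem}

The proof is completed in \S \ref{ss:end}. Freitag \cite{Fre} showed that the ring of modular forms of weight divisible by $4$ is the normalization of the ring generated by the theta series, and so the theorem has the following consequence.

\begin{corollary}\label{cor:normal}
The $\C$-algebra generated by the degree $n$ theta series of all positive definite even unimodular lattices is integrally closed if and only if $n\le 11$.
\end{corollary}


\subsection{Harmonic coefficients}


Now let $m$ be a positive multiple of $8$, and let $k\ge m/2$ be any integer. Suppose $L\subset \R^m$ is an even unimodular lattice, and $P$ is a pluriharmonic polynomial on $(\R^m)^n$ with $P(xA)=\det(A)^{k-m/2}P(x)$ for all $A\in \GL_n(\R)$. Then
\[
\sum_{x\in L^n} P(x)\, e^{\pi i \Tr (Q(x)Z)} \in M_k(\Gamma_n).
\]
Let $\Theta^n_{m,k}$ be the span of all such series. It equals $\Theta_k^n$ if $k=m/2$, and consists of cusp forms otherwise. We consider degrees $n\le m/2$; outside this range $\Theta^n_{m,k}=0$ as soon as $k\ge m/2+2$.

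B\"ocherer \cite{Bo2} proved that $S_k(\Gamma_n)\subset \Theta^n_{m,k}$ for $m>4n$. The true threshold turns out to be $m=3n$ in even weight, and $m=5n/2$ in odd weight.

\begin{theorem}\label{thm:B}
Suppose $k\ge 16$ is even and $n\le m/2\le k$. Then $S_k(\Gamma_n)\subset \Theta^n_{m,k}$ if and only if either $3n\le m$, or $3n=m+1$ and $S_{k-n+1}(\Gamma_1)=0$.
\end{theorem}

Forms of odd weight exist only in even degree.

\begin{theorem}\label{thm:C}
Suppose $k$ is odd, $n$ is even, and $n\le m/2<k$.
\begin{enumerate}
\item If $5n<2m$, then $S_k(\Gamma_n)=\Theta^n_{m,k}$.
\item If $5n=2m$, then $S_k(\Gamma_n)=\Theta^n_{m,k}$ if and only if every cuspidal eigenform for $\Gamma_2$ of weight $\Sym^{2k-2-3n/2}\otimes \det^{2+n/2}$ has nonzero central spinor $L$-value. All these $L$-functions have root number $+1$.
\item If $5n>2m$ and $k$ is large enough in terms of $m$, then $S_k(\Gamma_n)\neq \Theta^n_{m,k}$.
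\end{enumerate}
\end{theorem}

These are proved in \S \ref{ss:even} and \S \ref{ss:odd}. We do not prove the nonvanishing in (2), and we do not list the small weights omitted from (3).

For $n<m/2$, the obstruction to being a theta series is a summand $\pi[d]$ of the Arthur parameter with $d\ge m-2n$ even and $L(1/2,\pi)=0$. What must be found is how large $d$ can be for such a summand, and this is where the parity of $k$ enters. For the range $n\ge 2k-11$ of Theorem \ref{thm:A} a different argument is needed. We use the multiplicity formula to move a square integrable eigenform into Freitag's range, and B\"ocherer's description of the kernel of the theta map to come back down.

The use of Arthur parameters in the basis problem goes back to \cite{CL,CT}. Bergeron--Millson--M{\oe}glin \cite{BMM} used them to prove surjectivity of theta lifts onto the cohomology of orthogonal locally symmetric spaces, in a range that is also cut off at one third. M\"uller \cite{Mul} combined them with B\"ocherer's kernel theorem to study the linear independence of theta series.

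\begin{remark}\label{rem:inputs}
Like \cite{CL,CT,Mul}, we use Arthur's classification \cite{Art}, and inherit its reliance on the twisted weighted fundamental lemma; see \cite{AGIKMS}. We also use a recent nonvanishing theorem of Jin, recalled as Theorem \ref{thm:jin}. Its full strength is needed only when $3n=m$, which in Theorem \ref{thm:A} is the line $3n=2k$.
\end{remark}


\subsection{Notation}


Throughout, $m$ is a positive multiple of $8$. Siegel's operator is denoted
\[
\Phi\colon M_k(\Gamma_n)\to M_k(\Gamma_{n-1}),
\]
with the convention $M_k(\Gamma_0)=\C$.

An \emph{eigenform} is a nonzero eigenvector for the spherical Hecke algebras of $\Sp_{2n}(\Q_p)$ at all primes $p$. Its \emph{Satake parameters} at $p$ are the $2n+1$ eigenvalues of the corresponding conjugacy class in $\SO_{2n+1}(\C)$. They define the standard $L$-function $L(s,F)$. All $L$-functions are Euler products over the finite primes, normalized to have center $s=1/2$.


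\section{Arthur parameters of Siegel modular forms}
\label{s:parameters}


We first collect what we need about automorphic representations of level one, and state the multiplicity formula for holomorphic forms of scalar weight.

We then evaluate that formula in Lemma \ref{lem:parity}, and use the result to construct two families of eigenforms. These will supply the counterexamples of \S \ref{s:theta}.


\subsection{Cuspidal representations of level one}
\label{ss:cuspidal}


Let $\Pi$ be the set of self-dual cuspidal automorphic representations $\pi$ of the groups $\PGL_N$ over $\Q$ that are unramified at all primes and algebraic. The last condition means that the $N$ eigenvalues of the infinitesimal character, called the \emph{weights} of $\pi$, lie all in $\Z$ or all in $\frac12+\Z$. The weights are symmetric about $0$. We write $\dim(\pi)=N$. Each $\pi\in \Pi$ is either symplectic or orthogonal.

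The following facts can be found in \cite{CR} and \cite[\S 9.1]{CL}, except for the last, which is contained in \cite[Theorem F]{CL}.
\begin{itemize}
\item The only element of dimension $1$ is the trivial representation $1$.
\item The elements of dimension $2$ are the representations $\pi_f$ attached to eigenforms $f\in S_\kappa(\Gamma_1)$. They are symplectic, with weights $\pm(\kappa-1)/2$. Here $\kappa=12$, or $\kappa\ge 16$ is even.
\item The elements of dimension $3$ with distinct weights are the $\Sym^2\pi_f$, with weights $0,\pm(\kappa-1)$.
\item Let $k_1\ge k_2\ge 5$ have the same parity. Consider the cuspidal eigenforms for $\Gamma_2$ of weight $\Sym^{k_1-k_2}\otimes\det^{k_2}$ that are not Saito--Kurokawa lifts. Their spinor transfers are precisely the symplectic elements of dimension $4$ with positive weights
\begin{equation}\label{spin weights}
\frac{k_1+k_2-3}{2},\qquad \frac{k_1-k_2+1}{2}.
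\end{equation}
Their standard transfers are orthogonal elements of dimension $5$, with positive weights $k_1-1$ and $k_2-2$.
\item If $\pi\neq 1$ has integral weights, then it has a weight $\ge 11$.
\end{itemize}

Write $\eps(\pi\times\pi')$ for the root number of the Rankin--Selberg $L$-function, and set $\eps(\pi)=\eps(\pi\times 1)$. It equals $1$ if $\pi$ and $\pi'$ are both symplectic or both orthogonal. Suppose instead that $\pi$ has weights in $\frac12+\Z$, and $\pi'$ has integral weights among which $0$ occurs $z$ times. The root numbers are purely archimedean, and are given by
\begin{equation}\label{epsilon}
\eps(\pi)=\prod_{w}(-1)^{w+1/2},\qquad
\eps(\pi\times\pi')=\eps(\pi)^z\prod_{w}(-1)^{\#\{v\,:\,v>w\}} .
\end{equation}
Here $w$ runs over the positive weights of $\pi$ and $v$ over the weights of $\pi'$, both with multiplicity. See \cite[\S 8.2.21]{CL}. In particular $L(1/2,\pi_f)=0$ when $\kappa\equiv 2\pmod 4$. The converse is the main result of \cite{Jin}.

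\begin{theorem}[Jin]\label{thm:jin}
If $f\in S_\kappa(\Gamma_1)$ is an eigenform and $4\mid \kappa$, then $L(1/2,\pi_f)\neq 0$.
\end{theorem}

When $3n\ne m$ we will apply this only with $\kappa\le 52$, where it was verified earlier in \cite{CF}. The values away from the center are easier to control.

\begin{lemma}\label{lem:noncentral}
Let $\pi\in\Pi$ be nontrivial, and let $x\in\frac12\Z$. Then $L(x,\pi)$ is finite, and it is nonzero in each of the following cases:
\begin{enumerate}
\item $x\ge 1$;
\item $x\le 0$, the number $0$ is not a weight of $\pi$, and $x+w>0$ for every positive weight $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $L(s,\pi)$ is entire, and has no zeros with $\mathrm{Re}(s)\ge 1$ by \cite{JS}. In case (2) the archimedean factor is $\prod_{w>0}\Gamma_\C(s+w)$. It is finite and nonzero at both $x$ and $1-x$, so the functional equation reduces us to (1).
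\end{proof}


\subsection{The multiplicity formula}
\label{ss:multiplicity}


A \emph{block} is a symbol $\pi[d]$ with $\pi\in\Pi$ and $d\ge 1$, in which $\pi$ is symplectic if $d$ is even and orthogonal if $d$ is odd. We call $d$ its \emph{length} and $d\cdot\dim(\pi)$ its \emph{dimension}. We abbreviate $1[d]$ to $[d]$, and $\pi[1]$ to $\pi$.

A \emph{parameter} is a formal sum $\psi=\bigoplus_i\pi_i[d_i]$ of distinct blocks. Its $L$-function is
\begin{equation}\label{L factorization}
L(s,\psi)=\prod_i\prod_{j=0}^{d_i-1}L\Big(s+\frac{d_i-1}{2}-j,\ \pi_i\Big).
\end{equation}
Each weight $w$ of $\pi_i$ gives rise to the set
\[
\Big\{w-\frac{d_i-1}{2},\ w-\frac{d_i-3}{2},\ \ldots,\ w+\frac{d_i-1}{2}\Big\}.
\]
The union of these sets, with multiplicity, is the multiset of \emph{weights} of $\psi$. The sets with $w>0$ are called the \emph{segments} of $\psi$. Finally, put
\[
\eps_\psi(i)=\prod_{j\neq i}\eps(\pi_i\times\pi_j)^{\min(d_i,d_j)}\in\{\pm1\}.
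\]

\begin{definition}
Let $\psi$ be a parameter whose weights are
\begin{equation}\label{weights}
0,\ \pm(k-1),\ \pm(k-2),\ \ldots,\ \pm(k-n).
\end{equation}
It has \emph{type I} if $0$ occurs exactly once among the weights of all the $\pi_i$, the block in which it occurs has length $1$, and the segments of $\psi$ form a partition of $\{k-n,\ldots,k-1\}$.

It has \emph{type II} if $k\le n$ and, for some $e\in\{0,1\}$, it has a block $\pi_0[d_0]$ with the following properties: $d_0=2(n-k+e)+1$, the archimedean Langlands parameter of $\pi_0$ contains $\sgn^{k-e}$, and $d_i\le d_0$ whenever $0$ is a weight of $\pi_i$.
\end{definition}

A parameter of type I has exactly one block of odd dimension. If $k>n$, the other blocks have dimension divisible by $4$; see \cite[Corollary 8.2.15]{CL}.

\begin{theorem}[Arthur, Chenevier--Lannes, M{\oe}glin--Renard]\label{thm:AMF}
Let $k,n\ge 1$.
\begin{enumerate}
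\item
For every square integrable eigenform $F\in M_k(\Gamma_n)$ there is a unique parameter $\psi_F$ such that $L(s,F)$ and $L(s,\psi_F)$ have the same Euler factors. It has weights \eqref{weights}, it has type I or II, and it determines $F$ up to scaling.
\item
A parameter $\psi$ of type I is of the form $\psi_F$ if and only if every block $\pi_i[d_i]$ of even dimension satisfies
\begin{equation}\label{AMF}
\eps_\psi(i)=\begin{cases}
(-1)^{d_i\dim(\pi_i)/4} & \text{if $d_i$ is even}\\
(-1)^{b_i} & \text{if $d_i$ is odd.}
\end{cases}
\end{equation}
Here $b_i$ is the number of odd $j\in\{1,\ldots,n\}$ for which $k-j$ is a weight of $\pi_i$.
\item
Suppose $4\mid k$ and $n>k$, and that $\psi_F=\psi'\oplus[2(n-k)+1]$ has type II with respect to the block $[2(n-k)+1]$. For $N\ge n$ set
\[
\psi_N=\psi'\oplus[2(N-k)+1],
\]
and give its last block the index $0$. There are signs $\chi_i$, indexed by the blocks of $\psi'$, independent of $N$, and with $\prod_i\chi_i=1$, that have the following property. The parameter $\psi_N$ comes from a square integrable eigenform in $M_k(\Gamma_N)$ if and only if
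\begin{equation}\label{AMF II}
\eps_{\psi_N}(i)\cdot \eps_{\psi_N}(0)^{d_i\dim(\pi_i)}=\chi_i\qquad\text{for all } i\neq 0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
This is \cite[Theorem 1.5.2]{Art}, applied to everywhere unramified representations whose archimedean component is the lowest weight module of scalar weight $k$. For $k>n$ the explicit form above is \cite[Theorem 8.5.2]{CL}, which uses \cite{AMR}.

For $k\le n$, the real Arthur packets containing this module are determined in \cite[\S 7]{MR}. Its multiplicity in them is shown there to be one, and the associated character of the component group is computed in \cite[\S 18]{MR}. The global consequences are written out in \cite[\S 5.2]{CT}. We indicate the translation.

In \cite{MR}, type I is described by asking that $2k>n+1$ and that the segments be pairwise disjoint. This agrees with our definition, because a segment containing $-j\le 0$ also contains $j$.

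In (3), the component group is generated by the elements that act by $-1$ on the $i^{\mathrm{th}}$ block, by $(-1)^{d_i\dim(\pi_i)}$ on the last block, and trivially elsewhere. The sign $\chi_i$ is the value of the archimedean character on this generator. The localization $\psi'_\infty$ is a parameter for the trivial representation of the compact group $\mathrm O(2k)$, whose theta lift is our module in every degree $N$. The formula for the character involves $\psi'_\infty$ and $k$, but not $N$. Its value on the product of all the generators, which acts by $-1$ on $\psi'$, is $(-1)^{k/2}=1$.
\end{proof}

We will also use Weissauer's criterion for square integrability \cite[Satz 3]{Wei1}. Let $F\in M_k(\Gamma_n)$ be nonzero, and let $j\ge 0$ be minimal with $\Phi^{n-j}F\neq 0$. Then
\begin{equation}\label{L2}
F\text{ is square integrable}\iff j=n\ \text{ or }\ n+j\ge 2k.
\end{equation}
In particular, square integrable forms are cuspidal when $k\ge n$.


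\subsection{Eigenforms with a prescribed block}
\label{ss:constructions}


For a block whose length is even and large, the condition \eqref{AMF} does not depend on the position of its segments.

\begin{lemma}\label{lem:parity}
Let $\psi$ have type I, and let $\pi_i[d_i]$ be a block of even length. Assume that every block of odd length has length less than $d_i$. Then \eqref{AMF} holds for this block if and only if $k\dim(\pi_i)/2$ is even.
\end{lemma}

\begin{proof}
The blocks of even length contribute nothing to $\eps_\psi(i)$, and those of odd length contribute with an odd exponent.

For a positive weight $w$ of $\pi_i$, let $e_w$ be the number of elements of $\{k-n,\ldots,k-1\}$ lying above the segment centered at $w$. Thus
\[
w=k-e_w-\frac{d_i+1}{2}.
\]
The number of segments of odd length with center greater than $w$ is congruent to $e_w$ modulo $2$. As the weight $0$ occurs exactly once among the $\pi_j$, the formulas \eqref{epsilon} give
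\[
\eps_\psi(i)=\prod_w(-1)^{w+1/2+e_w}=\prod_w(-1)^{k-d_i/2}.
\]
The product has $\dim(\pi_i)/2$ factors. Comparing with \eqref{AMF} proves the claim.
\end{proof}

In even weight we can therefore fill $\{k-n,\ldots,k-1\}$ with segments coming from elliptic modular forms in any way we like. The resulting parameters include those of the lifts of Ikeda \cite{Ike1,Ike2}. For $k>n$, constructions of this kind appear in \cite{CL,Ato}.

\begin{proposition}\label{prop:even}
Suppose $k$ is even, and $n=d_1+\cdots+d_t$, where the $d_i$ are positive and even except that one of them may equal $1$. Set $s_i=d_1+\cdots+d_{i-1}$ and
\[
\kappa_i=\begin{cases}
2k-2s_i-d_i&\text{if $d_i$ is even}\\
k-s_i&\text{if $d_i=1$.}
\end{cases}
\]
Suppose we are given eigenforms $f_i\in S_{\kappa_i}(\Gamma_1)$. Then there is a square integrable eigenform $F\in M_k(\Gamma_n)$ with
\[
\psi_F=\sigma\oplus\bigoplus_{d_i\ \mathrm{even}}\pi_{f_i}[d_i],
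\]
where $\sigma=\Sym^2\pi_{f_i}$ if some $d_i=1$, and $\sigma=1$ otherwise.
\end{proposition}

\begin{proof}
The segment attached to $f_i$ is $\{k-s_i-d_i,\ldots,k-s_i-1\}$, so the parameter has type I. Its only block of odd length is $\sigma$. By Lemma \ref{lem:parity} all the other blocks satisfy \eqref{AMF}.
\end{proof}

We will mostly apply this with $k\ge 16$ to the following four sequences. In each row $n-e$ is assumed to be even and positive.
\begin{equation}\label{table}
\begin{array}{c|c|c}
e & (d_1,\ldots,d_t) & (\kappa_1,\ldots,\kappa_t)\\ \hline
0 & (n) & (2k-n)\\
1 & (1,\ n-1) & (k,\ 2k-n-1)\\
2 & (2,\ n-2) & (2k-2,\ 2k-n-2)\\
3 & (1,\ 2,\ n-3) & (k,\ 2k-4,\ 2k-n-3)
\end{array}
\end{equation}
The required eigenforms then exist as soon as $S_{2k-n-e}(\Gamma_1)\neq 0$.

In odd weight, Lemma \ref{lem:parity} leads us to use representations of dimension $4$ instead.

\begin{proposition}\label{prop:odd}
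Suppose either that $n\equiv 2\pmod 4$, $n\ge 6$, and $d=n/2-1$, or that $n\equiv 0\pmod 4$, $n\ge 20$, and $d=n/2-2$. For every sufficiently large $k$ there is an eigenform in $S_k(\Gamma_n)$ whose parameter has a block $\pi[d]$ with $\eps(\pi)=-1$.
\end{proposition}

\begin{proof}
Let $k_1\ge k_2\ge 5$ have the same parity. By Tsushima's formula \cite{Tsu}, the space of cusp forms for $\Gamma_2$ of weight $\Sym^{k_1-k_2}\otimes\det^{k_2}$ has dimension
\[
c\,(k_1-1)(k_2-2)(k_1-k_2+1)(k_1+k_2-3)+O(k_1^2)
\]
for a constant $c>0$. The main term is $\gg k_1^3$, and there are $O(k_1)$ Saito--Kurokawa lifts. It follows from \S \ref{ss:cuspidal} that $\Pi$ contains
\begin{itemize}
\item a symplectic $\pi$ of dimension $4$ with positive weights $w+d+1$ and $w$, for every large $w\in\frac12+\Z$;
\item an orthogonal $\sigma$ of dimension $5$ with positive weights $v+\delta$ and $v$, for any fixed odd $\delta\geq 1$ and every large $v\in\Z$.
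\end{itemize}
As $d$ is even, \eqref{epsilon} gives $\eps(\pi)=(-1)^{2w+d+2}=-1$.

Let us say that the integer $k-j$ is in \emph{position} $j$. The two segments of $\pi[d]$ are separated by exactly one position.

Suppose $n=2d+2$. Choose $\sigma$ with positive weights in positions $1$ and $d+2$, and choose $\pi$ so that the segments of $\pi[d]$ fill the remaining positions. Then $\pi[d]\oplus\sigma$ has type I, and satisfies \eqref{AMF} by Lemma \ref{lem:parity}.

Suppose $n=2d+4$. If $n\neq 24$, set $a=d+4$ and choose $\sigma$ with positive weights in positions $2$ and $3$. If $n=24$, set $a=12$ and choose $\sigma$ with positive weights in positions $23$ and $24$. In either case $a$ is even and $S_a(\Gamma_1)\neq 0$. Choose eigenforms $f\in S_{2k-a}(\Gamma_1)$ and $g\in S_a(\Gamma_1)$. By \cite{Ram}, the product $\tau=\pi_f\boxtimes\pi_g$ is an orthogonal element of $\Pi$ of dimension $4$. Its positive weights are $k-1$ and $k-a$.

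The positions not yet used form two intervals of length $d$, one on each side of $a$. Choose $\pi$ so that the segments of $\pi[d]$ fill them. Then
\[
\psi=\pi[d]\oplus\tau\oplus\sigma
\]
has type I, and the block $\pi[d]$ satisfies \eqref{AMF} by Lemma \ref{lem:parity}. For the block $\tau$ the right side of \eqref{AMF} is $-1$, since exactly one of its positions is odd. The left side is $\eps(\tau\times\pi)$. The weight $k-1$ exceeds both positive weights of $\pi$, and $k-a$ exceeds one of them, so this too is $-1$ by \eqref{epsilon}.

Theorem \ref{thm:AMF} now provides the eigenform, which is cuspidal because $k>n$.
\end{proof}


\section{The span of the theta series}
\label{s:theta}


We now compare the parameters of \S \ref{s:parameters} with those of theta series.

In \S \ref{ss:doubling} we recall two theorems of B\"ocherer, and translate the first into a condition on blocks. This condition settles the degrees $n\le m/2$, in \S \ref{ss:even} for even weight and in \S \ref{ss:odd} for odd weight. The degrees $n>k$ are the subject of \S \ref{ss:large}, and Theorem \ref{thm:A} is assembled in \S \ref{ss:end}.


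\subsection{Consequences of the doubling method}
\label{ss:doubling}


The space $\Theta^n_{m,k}$ is spanned by the theta lifts $\vartheta_n(v)$ of Hecke eigenforms $v$ of level one on the definite orthogonal group $\mathrm O_m$. Every nonzero lift is an eigenform. If $n\ge m/2$, its Satake parameters at $p$ are those of $v$ together with
\begin{equation}\label{rallis}
p^j,\qquad j\in\Z,\quad |j|\le n-m/2.
\end{equation}
See \cite{Ral} and \cite[\S 7.1]{CL}. In particular, any eigenform in $\Theta^n_{m,k}$ has the same Satake parameters as some $\vartheta_n(v)$.

When $k=m/2$, the forms $v$ are formal linear combinations of even unimodular lattices of rank $m$, and $\vartheta_n$ sends $L$ to $\theta_L^{(n)}$. In this case $\Phi\circ\vartheta_n=\vartheta_{n-1}$, and hence
\begin{equation}\label{Phi onto}
\Phi(\Theta_k^n)=\Theta_k^{n-1}.
\end{equation}

Both parts of the next theorem are proved by restricting a Siegel Eisenstein series to a product of two half-spaces, and comparing with the Siegel--Weil formula.

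\begin{theorem}[B\"ocherer]\label{thm:bocherer}
\
\begin{enumerate}
\item
If $n<m/2\le k$, an eigenform $F\in S_k(\Gamma_n)$ lies in $\Theta^n_{m,k}$ if and only if $L(m/2-n,F)\neq 0$.
\item
Let $v$ be a Hecke eigenvector in the space of formal linear combinations of even unimodular lattices of rank $m$, and let $j$ be minimal with $\vartheta_j(v)\neq 0$. Let $r\ge 0$. If the standard $L$-function $L(s,v)$ has no zero or pole at any integer greater than $r$, then $|j-m/2|\le r$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite{Bo2}, or \cite[\S 7.2]{CL}. Part (2) follows from \cite[Theorem 3.4]{Bo3}, restated in \cite[\S 4]{Mul}. That result identifies $|j-m/2|$ with the largest positive integer at which $L(s,v)$ has a zero or pole, or with $0$ if there is none.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose $n\le m/2\le k$, and let $F\in S_k(\Gamma_n)$ be an eigenform.
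\begin{enumerate}
\item If $n<m/2$, then $F\in\Theta^n_{m,k}$ if and only if $L(1/2,\pi)\neq 0$ for every block $\pi[d]$ of $\psi_F$ of even length $d\ge m-2n$.
\item If $\psi_F$ has a block $\pi[d]$ of even length $d\ge m-2n$ with $\eps(\pi)=-1$, then $F\notin\Theta^n_{m,k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $n<m/2$, so that $k>n$ and $\psi_F$ has type I. We evaluate the factors of \eqref{L factorization} at $s=m/2-n\ge 1$.

The block of odd dimension has length $1$. If it is nontrivial, its contribution is finite and nonzero by Lemma \ref{lem:noncentral}. If it is trivial then $n$ is even, because the other blocks have dimension divisible by $4$. In that case it contributes $\zeta(m/2-n)$ with $m/2-n\ge 2$.

Any other block $\pi[d]$ contributes values $L(x,\pi)$ with
\[
x\ge \frac m2-n-\frac{d-1}{2}.
\]
Here $0$ is not a weight of $\pi$, and each positive weight satisfies $w\ge k-n+(d-1)/2$. Thus $x+w>0$. By Lemma \ref{lem:noncentral}, these values are finite, and nonzero unless $x=1/2$. The point $x=1/2$ occurs exactly when $d$ is even and $d\ge m-2n$. Part (1) now follows from Theorem \ref{thm:bocherer}, and so does (2) for $n<m/2$.

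It remains to prove (2) when $n=m/2$. Suppose $F\in\Theta^n_{m,k}$. By \eqref{rallis} and the uniqueness of parameters, $\psi_F=\psi'\oplus[1]$, where $\psi'$ is the parameter of a level one automorphic representation of $\SO_m$. Let $\pi_i[d_i]$ be a block of even length. The multiplicity formula for $\SO_m$, found in \cite[Theorem 8.5.8]{CL} and proved in \cite{Tai}, requires
\[
\eps_{\psi'}(i)=(-1)^{d_i\dim(\pi_i)/4}.
\]
If $\psi_F$ has type I, then $\eps_{\psi_F}(i)$ has the same value by \eqref{AMF}. As $\eps_{\psi_F}(i)=\eps_{\psi'}(i)\,\eps(\pi_i)$, we find $\eps(\pi_i)=1$.

If $\psi_F$ has type II then $k=n=m/2$. By Theorem \ref{thm:AMF}, $F$ is the only cuspidal eigenform with its Satake parameters, up to scaling. Decomposing $\ker(\vartheta_{n-1})$ into Hecke eigenvectors, we may therefore write $F=\vartheta_n(v)$ with $v$ an eigenvector and $\vartheta_{n-1}(v)=0$. The precise result of \cite{Bo3} quoted in the proof of Theorem \ref{thm:bocherer} shows that $L(s,\psi')$ has no zero or pole at a positive integer. We use this to exclude a block $\pi[d]$ with $\eps(\pi)=-1$.

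Such a block contributes a zero of $L(s,\psi')$ at $s=1$, which could only be canceled by a block $[b]$ of $\psi'$. But type II with $k=n$ forces $b\le 3$, and $b=1$ is impossible because the blocks of $\psi_F$ are distinct. So $b=3$ and $e=1$. The block $\pi_0[3]$ in the definition of type II then contains $\sgn$ at the real place, so it is different from $[3]$. These two blocks would make $1$ a multiple weight of $\psi_F$, contrary to \eqref{weights}.
\end{proof}


\subsection{Even weight}
\label{ss:even}


\begin{proof}[Proof of Theorem \ref{thm:B}]
First suppose $3n\le m+1$. Then $n<m/2$, and every eigenform $F\in S_k(\Gamma_n)$ has a parameter of type I. Let $\pi[d]$ be a block of $\psi_F$ of even length $d\ge m-2n\ge n-1$. Its segments are disjoint subsets of a set with $n$ elements. Two such segments would force $n\ge 2d\ge d+2$, so there is only one. Hence $\pi=\pi_f$ for an elliptic eigenform $f$, and $d\le n$.

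If $3n\le m$, this forces $d=n$ and $3n=m$. Then $8\mid n$, and $f$ has weight $2k-n\equiv 0\pmod 4$. Theorem \ref{thm:jin} gives $L(1/2,\pi_f)\neq 0$, and so $S_k(\Gamma_n)\subset\Theta^n_{m,k}$ by Proposition \ref{prop:criterion}.

If $3n=m+1$, then $n\equiv 3\pmod 8$ and $d=n-1$. The rest of $\psi_F$ has dimension $3$, so it is $\Sym^2\pi_g$ for an elliptic eigenform $g$. Its positive weight is $k-1$ or $k-n$. Accordingly, the weights of $(f,g)$ are
\[
(2k-n-1,\ k)\qquad\text{or}\qquad(2k-n+1,\ k-n+1).
\]
In the first case $L(1/2,\pi_f)\neq 0$ by Theorem \ref{thm:jin}. If $S_{k-n+1}(\Gamma_1)=0$ the second case cannot occur, and therefore $S_k(\Gamma_n)\subset\Theta^n_{m,k}$.

If instead $S_{k-n+1}(\Gamma_1)\neq 0$, the second case does occur. Indeed, $2k-n+1\ge 18$, so Proposition \ref{prop:even} applies to the sequence $(n-1,1)$. As $2k-n+1\equiv 2\pmod 4$, the resulting cusp form is not in $\Theta^n_{m,k}$.

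Now suppose $3n\ge m+2$, so that $n\ge 4$. Choose $e\in\{0,1,2,3\}$ with $n+e\equiv 2\pmod 4$, and set $d=n-e$, which is even and positive. The integer
\[
d-(m-2n)=3n-m-e
\]
is even and at least $-1$, and so $d\ge m-2n$. The last weight in row $e$ of \eqref{table} is $\kappa=2k-n-e\equiv 2\pmod 4$. If $\kappa\ge 18$, Proposition \ref{prop:even} produces a cuspidal eigenform with a block $\pi_f[d]$ such that $\eps(\pi_f)=-1$. By Proposition \ref{prop:criterion} it is not in $\Theta^n_{m,k}$.

Because $4\mid m/2$, we have $n+e\le m/2+2$, and hence $\kappa\ge k-2$. Thus $\kappa<18$ only if $k=16$, $m=32$, and $n\in\{15,16\}$. In these two cases apply Proposition \ref{prop:even} to
\[
(d_1,d_2,d_3)=(1,4,10)\qquad\text{and}\qquad(d_1,d_2,d_3)=(2,2,12).
\]
The corresponding weights are $(16,26,12)$ and $(30,26,12)$. The form of weight $26$ gives a block of even length at least $m-2n$ with root number $-1$, and we conclude as before.
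\end{proof}


\subsection{Odd weight}
\label{ss:odd}


\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose $5n\le 2m$, so that $n<m/2$. Let $F\in S_k(\Gamma_n)$ be an eigenform, and let $\pi[d]$ be a block of $\psi_F$ of even length $d\ge m-2n\ge n/2$. Any segment of another block has length at most $n-d\le d$. Hence all blocks of odd length have length less than $d$. As $k$ is odd, Lemma \ref{lem:parity} shows that $4\mid\dim(\pi)$. The block therefore has at least two segments, and $2d\le n$.

If $5n<2m$ this is a contradiction. Thus no such block exists, and (1) follows from Proposition \ref{prop:criterion}.

If $5n=2m$, we find that $d=n/2$ and $\psi_F=\pi[d]\oplus[1]$, where $\pi$ has dimension $4$ and positive weights
\[
k-\frac{d+1}{2},\qquad k-\frac{3d+1}{2}.
\]
Conversely, $d=m/5$ is even, and Lemma \ref{lem:parity} shows that every symplectic $\pi\in\Pi$ with these weights arises from such an $F$. These are the weights \eqref{spin weights} with $(k_1,k_2)=(2k-n,\ n/2+2)$. There are no Saito--Kurokawa lifts, because $k_1>k_2$, and \eqref{epsilon} gives $\eps(\pi)=1$. Proposition \ref{prop:criterion} now proves (2).

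Suppose $5n>2m$ and $n<m/2$. If $n\equiv 2\pmod 4$, then $n\ge 6$ and $5n\ge 2m+2$, so $n/2-1\ge m-2n$. If $4\mid n$, then $5n\ge 2m+4$, so $n/2-2\ge m-2n$. In this case $m\ge 2n+8$, which also gives $n\ge 20$. Either way, Propositions \ref{prop:odd} and \ref{prop:criterion} produce a cusp form outside $\Theta^n_{m,k}$ for all large $k$.

Finally, suppose $n=m/2$. The polynomials $P$ defining $\Theta^n_{m,k}$ form an irreducible representation of $\mathrm O_{2n}(\R)$ with highest weight $(k-n,\ldots,k-n)$. By Weyl's formula it has dimension $O(k^{n(n-1)/2})$. There are finitely many lattices up to isometry, so the same bound holds for $\dim\Theta^n_{m,k}$. As $n$ is even, $\dim S_k(\Gamma_n)$ is asymptotic to a positive multiple of $k^{n(n+1)/2}$. This completes the proof of (3).
\end{proof}


\subsection{Degree larger than the weight}
\label{ss:large}


In this subsection $k\ge 16$ is a multiple of $4$, and $m=2k$. We assume $n>k$, and abbreviate $r=n-k$.

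\begin{proposition}\label{prop:middle}
If $k<n\le 2k-12$, there is an eigenform in $S_k(\Gamma_n)$ that does not lie in $\Theta_k^n$.
\end{proposition}

\begin{proof}
If $2k-n\in\{14,15\}$, put $e=2k-n-12$. Otherwise let $e\in\{0,1\}$ have the parity of $n$. In all cases $S_{2k-n-e}(\Gamma_1)\neq 0$. Let $F$ be an eigenform given by Proposition \ref{prop:even} and row $e$ of \eqref{table}.

By Deligne's theorem, each Satake parameter of $F$ at $p$ has absolute value either $1$ or $p^x$ with $x\in\frac12+\Z$. In particular $p^r$ is not one of them, and so $F\notin\Theta_k^n$ by \eqref{rallis}. If $\Phi F$ were nonzero, the Zharkovskaya relation between Hecke operators and $\Phi$ would also make $p^r$ a Satake parameter. Hence $F$ is cuspidal.
\end{proof}

To treat the remaining degrees, we first determine the shape of the parameters that occur in them.

\begin{lemma}\label{lem:shape}
Suppose $n\ge 2k-11$, and let $F\in M_k(\Gamma_n)$ be a square integrable eigenform. Then
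\[
\psi_F=\psi'\oplus[2r+1]
\]
has type II with respect to the block $[2r+1]$. At most one block of $\psi'$ has length greater than $2r+1$. If there is one, it has the form $\pi_f[d]$ with $\eps(\pi_f)=1$.
\end{lemma}

\begin{proof}
The hypothesis says that $r\ge k-11$.

Suppose $\psi_F$ has type I. One of its segments has smallest element $-r$. The center of that segment is positive, so its largest element is at least $r+1$ and its length $d$ is at least $2r+2$. Let $\pi[d]$ be the block to which it belongs. As $d>1$, the number $0$ is not a weight of $\pi$.

If $\dim(\pi)=2$, the center of the segment is at least $11/2$, and its largest element is at least $r+11\ge k$. If $\dim(\pi)>2$, the block has a second segment, which lies above the first. The largest element of this second segment is at least
\[
r+1+d\ge 3r+3\ge 3k-30\ge k.
\]
Both conclusions are impossible, since all segments lie in $\{-r,\ldots,k-1\}$.

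Thus $\psi_F$ has type II, with respect to some block $\pi_0[2(r+e)+1]$. The weights of $\pi_0$ are integers. If $\pi_0\neq 1$, one of them is at least $11$, and $\psi_F$ has a weight that is at least $r+11$. This exceeds the largest number $\max(k-1,r)$ in \eqref{weights}. Hence $\pi_0=1$. As $\sgn^{k-e}$ must then be trivial, we have $e=0$.

Call a block of $\psi'$ \emph{long} if its length is at least $2r+2$. By the definition of type II, a long block is not of the form $[d]$. The dimension of $\psi'$ is $2k$, and
\[
3(2r+2)\ge 6k-60>2k.
\]
So there is at most one long block, and it has the form $\pi_f[d]$.

Suppose there is one. Multiply the equalities \eqref{AMF II}, for $N=n$, over all $i\neq 0$. Because $\prod_i\chi_i=1$ and $\psi'$ has even dimension, the result is $\prod_{i\neq 0}\eps_{\psi_F}(i)=1$. The product of $\eps_{\psi_F}(i)$ over all $i$, including $0$, is also $1$, as each pair of blocks contributes to it twice. Therefore
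\[
1=\eps_{\psi_F}(0)=\prod_{i\neq 0}\eps(\pi_i)^{\min(d_i,2r+1)}.
\]
A block of odd length has $\eps(\pi_i)=1$, and a block of even length that is not long appears with an even exponent. What remains of the product is $\eps(\pi_f)$.
\end{proof}

\begin{theorem}\label{thm:large}
If $n\ge 2k-11$, then $\Theta_k^n=M_k(\Gamma_n)$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:B} gives $S_k(\Gamma_j)\subset\Theta_k^j$ for $j\le 10$. By \eqref{Phi onto} and induction on $j$, it follows that $M_k(\Gamma_{10})=\Theta_k^{10}$. Using \eqref{Phi onto} again, every element of $M_k(\Gamma_n)$ is congruent modulo $\Theta_k^n$ to one killed by $\Phi^{n-10}$. Such a form is square integrable by \eqref{L2}, since $n+11\ge 2k$. The space of square integrable forms has a basis of eigenforms, so it suffices to prove that every square integrable eigenform $F$ lies in $\Theta_k^n$.

Write $\psi_F=\psi'\oplus[2r+1]$ as in Lemma \ref{lem:shape}, and fix $N>\max(n,2k)$. Passing from $\psi_F=\psi_n$ to $\psi_N$ changes the signs $\eps_\psi(i)$ only through the factors
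\[
\eps(\pi_i)^{\min(d_i,\,2(N-k)+1)}.
\]
If $d_i\le 2r+1$ the exponent does not change, and otherwise $\eps(\pi_i)=1$ by the lemma. Thus \eqref{AMF II} holds for $\psi_N$, and $\psi_N$ is the parameter of an eigenform in $M_k(\Gamma_N)$.

Freitag's theorem \cite{Fre} says that $M_k(\Gamma_N)=\Theta_k^N$. By \eqref{rallis}, there is therefore a Hecke eigenvector $v$ in the span of the lattices of rank $2k$ such that
\[
L(s,v)=L(s,\psi'),
\]
with equality of all Euler factors.

We claim that this function is finite and nonzero at every integer $t\ge r+1$. Consider the contribution of each block of $\psi'$ to \eqref{L factorization}.
\begin{itemize}
\item
A block $[d]$ has $d\le 2r-1$, because $d\le 2r+1$ and the blocks of $\psi_F$ are distinct. It contributes values $\zeta(x)$ with $x\ge 2$.
\item
A block $\pi[d]$ with $\pi\neq 1$ and $d\le 2r+1$ contributes values $L(x,\pi)$ with $x\ge 1$. These are finite and nonzero by Lemma \ref{lem:noncentral}.
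\item
Suppose there is a long block $\pi_f[d]$, and let $w$ be the positive weight of $\pi_f$. The weights of $\psi'$ are $0,0,\pm 1,\ldots,\pm(k-1)$. As $1$ occurs only once, $w\ge (d-1)/2$. The block contributes values $L(x,\pi_f)$ with $x+w\ge t>0$. These are finite and nonzero by Lemma \ref{lem:noncentral} if $x\neq 1/2$, and by Theorem \ref{thm:jin} if $x=1/2$.
\end{itemize}
This proves the claim.

By Theorem \ref{thm:bocherer}, the least $j$ with $\vartheta_j(v)\neq 0$ satisfies $|j-k|\le r$. In other words,
\[
2k-n\le j\le n.
\]
The second inequality shows that $\vartheta_n(v)\neq 0$. The first shows, by \eqref{L2}, that $\vartheta_n(v)$ is square integrable. Its parameter is $\psi'\oplus[2r+1]=\psi_F$ by \eqref{rallis}. Part (1) of Theorem \ref{thm:AMF} now implies that $F$ is a multiple of $\vartheta_n(v)$.
\end{proof}


\subsection{Solution of the basis problem}
\label{ss:end}


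\begin{proof}[Proof of Theorem \ref{thm:A}]
For $k\in\{4,8,12\}$, equality in every degree is proved in \cite[\S 5]{CT}. Assume $k\ge 16$, and apply Theorem \ref{thm:B} with $m=2k$.

The equation $3n=2k+1$ means that $(k,n)=(12a+4,\ 8a+3)$ for some $a\ge 1$, and then $k-n+1=4a+2$. The space $S_{4a+2}(\Gamma_1)$ vanishes exactly for $a\in\{1,2,3\}$, which gives the three exceptional pairs. So, for $n\le k$, we have $S_k(\Gamma_n)\subset\Theta_k^n$ if and only if $3n\le 2k$ or $(k,n)$ is exceptional.

When this inclusion holds in degree $n\le k$, it therefore holds in all smaller degrees. Induction using \eqref{Phi onto} then gives $M_k(\Gamma_n)=\Theta_k^n$. This settles all $n\le k$. The degrees $k<n\le 2k-12$ are covered by Proposition \ref{prop:middle}, and the degrees $n\ge 2k-11$ by Theorem \ref{thm:large}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
A product of theta series is the theta series of the orthogonal sum, so the algebra in question is $\bigoplus_{4\mid k}\Theta_k^n$. By \cite{Fre}, it is integrally closed if and only if $\Theta_k^n=M_k(\Gamma_n)$ for all $k\equiv 0\pmod 4$.

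If $n\le 11$, the only pair with $k\ge 16$ and $2k/3<n$ is the exceptional pair $(16,11)$, so equality always holds. If $12\le n\le 20$, it fails for $k=16$. If $n>20$, let $k$ be the multiple of $4$ with $n/2+6\le k<n/2+10$. Then $16<k<n\le 2k-12$, and it fails again.
\end{proof}


\end{document}
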